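\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ind}{\operatorname{ind}}

\title{Prescribing Morse scalar curvatures:\\ blowing-up solutions of arbitrary energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We classify all blowing-up solutions of the prescribed scalar curvature equation and of its subcritical approximation on closed manifolds of dimension $n\ge5$, for positive Morse functions whose Laplacian does not vanish at critical points. Nothing is assumed about the energy or the weak limit. A blow-up point carries either one bubble or, only if $n\ge7$, an infinite tower attached to a singular limit. Hence the energy bound in the classification of Malchiodi and Mayer is superfluous in every dimension, and so is the zero weak limit if $n=5$. We prove existence and uniqueness and compute the Morse index when the limit is non-degenerate. Finally we show that for $n\ge7$ infinite towers occur on every manifold of positive Yamabe invariant, for a $C^2$-open and $C^0$-dense set of curvatures.
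\end{abstract}

\tableofcontents

\section{Introduction}

Let $(M^n,g_0)$ be a closed connected manifold of positive Yamabe invariant and $K$ a positive function on $M$. The metric $u^{4/(n-2)}g_0$ has scalar curvature $K$ exactly when
\begin{equation}\label{eq:crit}
L_{g_0}u=-c_n\Delta_{g_0}u+R_{g_0}u=Ku^{\frac{n+2}{n-2}},\quad u>0,\qquad c_n=\frac{4(n-1)}{n-2}.
\end{equation}
Kazdan and Warner \cite{KW1} found obstructions to solving this equation, and its solutions may concentrate along \emph{bubbles}. A classical way to restore compactness is to study
\begin{equation}\label{eq:sub}
L_{g_0}u=Ku^{p},\quad u>0,\qquad p=\frac{n+2}{n-2}-\tau,
\end{equation}
whose solutions are the non-zero critical points of
$$
I_\tau(u)=\frac12\|u\|^2-\frac1{p+1}\int Ku_+^{p+1},\qquad \|u\|^2=\int uL_{g_0}u .
$$
One then has to describe the solutions that diverge as $\tau\to0$. We do this for Morse functions satisfying
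\begin{equation}\label{eq:nd}
\{\nabla K=0\}\cap\{\Delta K=0\}=\emptyset .
\end{equation}

On $S^3$ and $S^4$ all blow-ups are isolated simple, which leads to existence criteria of Bahri--Coron type, see \cite{BC,CGY,SZ,Li1,Li2}. In higher dimensions the same holds under a flatness condition \cite{Li1}, which Morse functions violate. For the critical equation on the round sphere, Chen and Lin \cite{CL1,CL3} went below this flatness by the method of moving planes. Their results include pointwise estimates near critical points of $K$, compactness on $S^5$ and an energy bound on $S^6$. On the other hand, solutions of unbounded energy exist for some rotationally symmetric curvatures \cite{CL2,WY}.

On general manifolds with $n\ge5$, Malchiodi and Mayer \cite{MM1,MM2} proved that the blow-ups of \eqref{eq:sub} with \emph{bounded energy and zero weak limit} correspond bijectively to the non-empty subsets of
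$$
\cC_-=\{\nabla K=0\}\cap\{\Delta K<0\},
$$
and they computed the Morse indices. Applications are given in \cite{MM3}. In the introduction of \cite{MM1} they expect that a bound on the Morse index can replace the one on the energy, and they ask about non-zero weak limits. The latter were treated by Ahmedou, Ben Ayed and El Mehdi \cite{ABE1} on the round sphere for $n\ge7$, again with bounded energy. The case $n=6$ is stated as open, even on the sphere, in \cite[Remark 1.2]{AB}.

Here we remove both assumptions. Set
$$
\kappa=\frac{K}{4n(n-1)},\qquad \beta=-\frac{2}{(n-2)^2}\frac{\Delta K}{K},\qquad \gamma=\frac{4\,\Gamma(n)}{(n-2)\Gamma(n/2)^2}.
$$
Given a function $\omega$, let $\beta_\omega=\beta-\frac14K\omega$ if $n=6$ and $\beta_\omega=\beta$ otherwise. The bubbles on $\R^n$ and on $M$ are
$$
U_{z,t}(y)=\Big(\frac{t}{t^2+|y-z|^2}\Big)^{\frac{n-2}2},\quad U=U_{0,1},\quad
\varphi_{\xi,\mu}=\kappa(\xi)^{\frac{2-n}4}\Big(\frac{\mu}{\mu^2+d(\xi,\cdot)^2}\Big)^{\frac{n-2}2}.
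$$

\begin{thm}\label{t:class}
Let $n\ge5$ and let $K\in C^2(M)$ be a positive Morse function satisfying \eqref{eq:nd}. Let $u_k$ solve \eqref{eq:sub} with $0\le\tau_k\to0$ and $\max u_k\to\infty$. Along a subsequence the blow-up points form a set $S\subset\cC_-$, we have $u_k\le Cd(\cdot,S)^{\frac{2-n}2}$, and $u_k\to\omega\ge0$ in $C^2_{loc}(M\setminus S)$. If $n=5$, then $\omega\equiv0$. Each $\xi\in S$ is of one of two types.
\begin{enumerate}
\item[\rm(S)] \emph{A single bubble.} The limit $\omega$ is bounded near $\xi$, and there are $\mu_k\to0$ with
$$
u_k-\omega-\varphi_{\xi,\mu_k}\to0\ \text{ in $W^{1,2}$ near $\xi$},\qquad \tau_k/\mu_k^2\to\beta_\omega(\xi).
$$
\item[\rm(T)] \emph{An infinite tower.} Here $n\ge7$, and $\omega\notin L^{\frac{2n}{n-2}}$ near $\xi$. There are $N_k\to\infty$ and radii $\mu_{1,k}>\dots>\mu_{N_k,k}$ with $\lim_k\mu_{j,k}>0$ for each $j$. As $j,k\to\infty$ with $j\le N_k$, we have $\mu_{j,k}\to0$ and
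\begin{equation}\label{eq:tower}
\tau_k+\gamma\Big(\frac{\mu_{j,k}}{\mu_{j-1,k}}\Big)^{\frac{n-2}2}=(\beta(\xi)+o(1))\mu_{j,k}^2,
\end{equation}
where $\tau_k=o(\mu_{j,k}^2)$ if $j<N_k$. In the same limit the rescalings $(\kappa(\xi)r^2)^{\frac{n-2}4}u_k(\exp_\xi ry)$ with $r=\mu_{j,k}$ converge to $U$ in $C^2_{loc}(\R^n\setminus\{0\})$. They converge to zero if $r=r_k\to0$ and $\min_j|\log(r_k/\mu_{j,k})|\to\infty$.
\end{enumerate}
\end{thm}

For the converse, write $\ind$ for the Morse index with respect to $I_\tau$, so that $\ind(0)=0$, and $m(K,\xi)$ for the Morse index of $K$ at $\xi$.

\begin{thm}\label{t:ex}
Let $n,K$ be as above. Let $\omega=0$, or let $n\ge6$ and $\omega$ be a non-degenerate solution of \eqref{eq:crit}. Let $\emptyset\ne S\subset\cC_-$ with $\beta_\omega>0$ on $S$. For small $\tau>0$ there is a non-degenerate solution $u_{\tau,\omega,S}$ of \eqref{eq:sub} which, as $\tau\to0$, has limit $\omega$ and blow-up set $S$, and
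$$
\ind(u_{\tau,\omega,S})=\ind(\omega)+\sum_{\xi\in S}\big(1+n-m(K,\xi)\big).
$$
Any sequence in Theorem \ref{t:class} with this limit and blow-up set satisfies $\tau_k>0$ and $u_k=u_{\tau_k,\omega,S}$ for large $k$.
\end{thm}

The solutions $u_{\tau,0,S}$ are those of \cite{MM2}, where the index is smaller by one because the functional is scale invariant. On $S^n$ with $n\ge7$ the solutions with $\omega\neq0$ are those of \cite{ABE1}. The new points in Theorem \ref{t:ex} are non-zero limits on general manifolds, the case $n=6$, and uniqueness without an energy bound.

\begin{corollary}\label{c:main}
Let $n,K$ be as above.
\begin{enumerate}[label=\rm(\roman*)]
\item A blowing-up sequence tending to zero almost everywhere has bounded energy, and for large $k$ it consists of solutions $u_{\tau_k,0,S}$.
\item If $n=5$, there are no other blow-ups, and the solutions of \eqref{eq:crit} form a compact set.
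\item If $n\le6$, all solutions with small $\tau\ge0$ satisfy $\|u\|\le C$.
\item If $n\ge7$, all solutions with small $\tau>0$ satisfy $\|u\|^2\le C\log\log(1/\tau)$.
\end{enumerate}
\end{corollary}

One might hope that (T) never occurs, at least for generic $K$. This fails on every manifold, and the bound in (iv) is optimal.

\begin{thm}\label{t:tower}
Let $n\ge7$. There is a $C^2$-open set of positive Morse functions satisfying \eqref{eq:nd}, which is $C^0$-dense among positive continuous functions, such that for each $K$ in it
\begin{enumerate}[label=\rm(\roman*)]
\item equation \eqref{eq:crit} has, for every $N\ge1$, a solution with $N/C\le\|u\|^2\le CN$;
\item equation \eqref{eq:sub} has solutions $u_k$ with $0<\tau_k\to0$ and $\|u_k\|^2\ge c\log\log(1/\tau_k)$.
\end{enumerate}
\end{thm}

\begin{remark}\label{r:intro}
\begin{enumerate}[label=(\roman*)]
\item In case (T) we have $\ind(u_k)\to\infty$, since the bubbles, cut off to disjoint annuli, are negative directions. So a bound on the Morse index implies a bound on the energy, whatever the limit.
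\item Non-zero limits occur on every manifold with $n=6$. Indeed, by Lemma \ref{l:dense} a non-degenerate solution exists for some $K$ and persists under $C^0$-small changes of $K$. Such a change can create a maximum point with $\beta_\omega>0$.
\item Theorem \ref{t:class} remains true if $u_k$ solves the equation for $K_k$ and $K_k\to K$ in $C^2$. The bubbles and the pointwise bound are then centred at the critical points of $K_k$. This is the version we prove.
\item Arbitrarily many solutions for curvatures close to a constant on $S^n$ were found in \cite{ABE2}. Theorem \ref{t:tower} gives infinitely many for a fixed $K$, without symmetry. We make no uniqueness claim for towers.
\end{enumerate}
\end{remark}

To prove Theorem \ref{t:class} we look at the highest point where $u$ is too large to belong to a bubble centred at a critical point. Everything higher is then confined near the critical set, where it enters the Pohozaev identities only through small terms and one term of favourable sign. These identities force the chosen bubble to be centred after all, so bubbles never need to be counted. The argument combines the top-down ordering of \cite{MM1} with local Pohozaev identities on a radius of influence, as in \cite{Li1,Dr}. Theorem \ref{t:ex} uses a finite-dimensional reduction, cf. \cite{Ba,MM2}. Theorem \ref{t:tower} follows from the first two by a continuation in $\tau$, which shows that the solutions with $N$ and with $N-1$ bubbles have the same degree modulo two.

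The paper is organized as follows. Section \ref{s:prel} fixes notation and recalls known facts. In Section \ref{s:centre} we show that all bubbles are centred at critical points. Theorems \ref{t:class}, \ref{t:ex} and \ref{t:tower} are proved in Sections \ref{s:class}, \ref{s:ex} and \ref{s:tower}. The Appendix contains a density lemma and a list of constants.

\section{Preliminaries}\label{s:prel}

Let $K\in C^2(M)$ be a positive Morse function with critical set $\cC$. Condition \eqref{eq:nd} is not used before the proof of Theorem \ref{t:class}. As in \cite{LP}, choose $g=\phi^{4/(n-2)}g_0$ with $\phi=1+O(d(\cdot,\cC)^2)$ and $\mathrm{Ric}_g=0$ on $\cC$. Replacing $u$ by $u/\phi$ does not affect the statements above, and turns \eqref{eq:sub} into
\begin{equation}\label{eq:E}
Pu:=-\Delta_gu+hu=n(n-2)fu^p,\qquad h=R_g/c_n,
\end{equation}
with $f=\kappa\phi^{-\tau}$. We will also allow other coefficients $f$ close to $\kappa$. The Green function of $P$ satisfies $G\simeq d^{2-n}$, and $(n-2)\sigma d^{n-2}G\to1$ uniformly as $d\to0$, where $\sigma=|S^{n-1}|$.

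\medskip\noindent{\bf Notation.} We write $p_*=\frac{n+2}{n-2}$, $2^*=p_*+1$, $c_0=\int U^{2^*}$ and $a=\frac2{p-1}$. Thus $a\ge\frac{n-2}2$, $a=\frac{n-2}2+O(\tau)$ and $ap=a+2$. The symbol $\simeq$ denotes two-sided bounds up to constants. We often omit the index $k$ and pass to subsequences without mention. In normal coordinates at $\xi\in\cC$, let $Q=\nabla^2K(\xi)/K(\xi)$ and let $Z^{ij}(y)$ be the quadratic Taylor term of $g^{ij}$. Then $Z^{ii}=0$ and $Z^{ij}y_j=0$. Expanding $Z$ around $z$ and using parity, we get
\begin{equation}\label{eq:Z}
\int Z^{ij}\partial_iU_{z,t}\partial_jU_{z,t}=0,\qquad \int \nabla Z^{ij}\,\partial_iU_{z,t}\partial_jU_{z,t}=0\qquad\text{for all }z,t .
\end{equation}

In coordinates, \eqref{eq:E} and its rescalings have the form
\begin{equation}\label{eq:loc}
-\partial_i(A^{ij}\partial_jv)+Hv=Fv^p .
\end{equation}
Let $B$ be a ball with centre $z$ and outer normal $\mathbf n$, let $X=y-z$, and put
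$$
T_{il}=A^{ij}\partial_jv\,\partial_lv-\delta_{il}\Big(\frac12A(\nabla v,\nabla v)-\frac{Fv^{p+1}}{p+1}\Big),\qquad
\mathcal P=\int_{\partial B}\Big(T_{il}X_l+\frac{n-2}2vA^{ij}\partial_jv\Big)\mathbf n_i .
$$
The divergence theorem gives the Pohozaev identities
\begin{align}
\int_{\partial B}T_{il}\mathbf n_i&=\int_BY_l,\qquad
Y_l=\frac{\partial_lF\,v^{p+1}}{p+1}-\frac12\partial_lA^{ij}\partial_iv\,\partial_jv+Hv\,\partial_lv,\label{eq:trans}\\
\mathcal P&=\frac{(n-2)\tau}{2(p+1)}\int_BFv^{p+1}+\int_B\Big(X\cdot Y+\frac{n-2}2Hv^2\Big).\label{eq:dil}
\end{align}

\begin{lemma}[\cite{CGS}]\label{l:cgs}
A positive solution $V$ of $-\Delta V=n(n-2)V^{p_*}$ on $\R^n\setminus\{0\}$ is either some $U_{z,t}$, or it is singular and radial. In the second case $\mathcal P<0$ on $B_1(0)$.
\end{lemma}

For the last assertion write $V=r^{\frac{2-n}2}\psi(\log r)$. Then $\mathcal P/\sigma=\frac12\dot\psi^2-\frac{(n-2)^2}8\psi^2+\frac{(n-2)^2}2\psi^{2^*}$ is the conserved energy of $\psi$. Positive energy makes $\psi$ change sign, and zero energy gives $U_{0,t}$.

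\begin{lemma}\label{l:reg}
Let $v>0$ solve \eqref{eq:loc} on $B_s(y)$ with $\tau$ small. Suppose that, after dilation to the unit ball, $A$, $s^2H$ and $F$ are bounded in $C^2$ and $A$ is uniformly elliptic.
\begin{enumerate}[label=\rm(\roman*)]
\item If $s^2v^{p-1}\le\Lambda$, then $\sum_{j\le2}s^j|\nabla^jv(y)|\le C(\Lambda)\inf_{B_{s/2}(y)}v$.
\item There is $\eta_0>0$ such that $\int_{B_s(y)}v^{(p-1)n/2}\le\eta_0$ implies $s^2v^{p-1}\le C$ on $B_{s/2}(y)$.
\end{enumerate}
\end{lemma}

Both statements are scale invariant. The first consists of the Harnack and Schauder estimates. The second is the usual iteration for a potential, here $Fv^{p-1}$, which is small in $L^{n/2}$, cf. \cite{BK}.

\section{Location of the bubbles}\label{s:centre}

Let $u_k$ solve \eqref{eq:E} with coefficients $f_k$ and $0\le\tau_k\to0$. For numbers $\mu_k\to0$ and points $x_k$ consider the following conditions.
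\begin{enumerate}[label=(H\arabic*)]
\item The $f_k$ are bounded in $C^2$ and converge to $\kappa$ in $C^1$. For each $\xi\in\cC$ there is a critical point $\xi_k\to\xi$ of $f_k$. If $d_k$ is the distance to the set of these points, then $\nabla^2(f_k-\kappa)\to0$ uniformly on $\{d_k\ge\delta\mu_k\}$ for every $\delta>0$.
\item $u_k^{p-1}\le C\max\{\mu_k^{-2},d_k^{-2}\}$ on $M$.
\item $d_k(x_k)\ge c\mu_k$ and $u_k(x_k)^{p-1}\ge c\mu_k^{-2}$.
\end{enumerate}
Condition (H1) holds whenever $f_k\to\kappa$ in $C^2$. The weaker form is needed only in Section \ref{s:tower}.

\begin{proposition}\label{p:key}
Assume {\rm(H1)--(H3)}. Along a subsequence $x_k\to\xi\in\cC$, $d_k(x_k)=O(\mu_k)$, $\tau_k=O(\mu_k^2)$, $\beta(\xi)\ge0$, and for some $t>0$
$$
v_k(y):=(\kappa(\xi)\mu_k^2)^{\frac1{p-1}}u_k(\exp_{\xi_k}\mu_ky)\longrightarrow U_{0,t}\quad\text{in }C^2_{loc}(\R^n\setminus\{0\}).
$$
If $t=1$, there are $r_k\simeq\mu_k^{\frac{n-4}{n-2}}$ such that $v_k\le C|y|^{2-n}$ for $1\le|y|\le r_k/\mu_k$, and
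\begin{equation}\label{eq:bal}
\tau_kE_k+\gamma\big(\kappa(\xi)\mu_k^2\big)^{\frac{n-2}4}\Omega_k(r_k)=(\beta(\xi)+o(1))\mu_k^2,
\end{equation}
where
$$
\Omega_k(r)=n(n-2)\int_{M\setminus B_r(\xi_k)}G(\xi_k,\cdot)f_ku_k^p .
$$
Here $1-o(1)\le E_k\le C(1+\int_{B_1}v_k^{p+1})$, and $E_k\to1$ if $v_k$ is bounded on $B_1$.
\end{proposition}

\begin{proof}
Let $x_k\to\xi$. If $\xi\notin\cC$, put $\xi_k=x_k$. Define $v=v_k$ as in the statement and let $z=z_k$ be the $y$-coordinate of $x_k$, so that $\mu|z|\to0$. We work in regions where $\mu|y|=o(1)$. There $v$ solves \eqref{eq:loc} with $A\to\mathrm{Id}$, $F\to n(n-2)$, $|\nabla A|\le C\mu^2|y|$ and $|H|\le C\mu^2$. If $\xi\in\cC$, then $v\le C\max\{1,|y|^{-a}\}$, and by (H1) and the choice of $g$
\begin{equation}\label{eq:coef}
\begin{gathered}
\nabla A=\mu^2(\nabla Z+o(|y|)),\qquad H=o(\mu^2),\\
|\nabla F|\le C\mu^2|y|,\qquad \nabla F=n(n-2)\mu^2\big(Qy+o(1+|y|)\big).
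\end{gathered}
\end{equation}
If $\xi\notin\cC$, then $v\le C$ and $\nabla F=n(n-2)\mu(\nabla\log\kappa(\xi)+o(1))$.

\medskip\noindent{\bf The profile.} If $\xi\notin\cC$ or $|z|\to\infty$, then $v(z+\cdot)$ converges in $C^2_{loc}(\R^n)$ to a solution which is positive by (H3), hence to a bubble. Otherwise $v$ converges on $\R^n\setminus\{0\}$ to a positive solution. On $B_1(0)$ we have $v+|y||\nabla v|\le C|y|^{-a}$, so \eqref{eq:dil} and $\tau\ge0$ give $\mathcal P\ge-C\mu^2$. By Lemma \ref{l:cgs} the limit is again a bubble. After multiplying $\mu$ by a constant and moving $z$ by a bounded amount, we may thus assume that
$$
v(z+\cdot)\to U\quad\text{in $C^2_{loc}$, away from the limit of $-z$ if $z$ is bounded.}
$$
We have to show that $\xi\in\cC$ and $z\to0$. If $|z|\to\infty$, let $V_0\ge0$ be the limit of $v$ itself on $\R^n\setminus\{0\}$. Otherwise put $V_0=0$.

\medskip\noindent{\bf The radius of influence.} Regard $v$ as a function on $M$, and let $\hat d=d/\mu$ and $\hat G=(n-2)\sigma\mu^{n-2}G\simeq\hat d^{\,2-n}$. Green's formula reads $v=\int\hat G\,d\nu$ for a positive measure $\nu$ on $M$, which in our coordinates is $Fv^pdy/((n-2)\sigma)$. Since $v^p$ is uniformly integrable near the origin,
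$$
\lim_{T\to\infty}\lim_k\nu(B_T(z))=\frac n\sigma\int U^{p_*}=1 .
$$
Comparing Green's formulae for $v$ and $U$ at a point of convergence, we also find
$$
\lim_{T\to\infty}\limsup_k\int_{M\setminus B_T(z)}\hat d(z,\cdot)^{2-n}d\nu=0 .
$$
Hence the continuous non-decreasing function
$$
\mathfrak m(r)=\int_M\min\big\{1,(r/\hat d(z,\cdot))^{n-2}\big\}d\nu
$$
satisfies $\limsup_k\mathfrak m(r)\le1$ for each fixed $r$. Fix a small $\eta>0$, and let $R=R_k$ be the largest number with
$$
R\le\mu^{-\frac2{n-2}}\quad\text{and}\quad\mathfrak m(R)\le1+\eta .
$$
Then $R\to\infty$ and $\mu R\to0$. For a fixed $T_0$ and large $k$ we have
\begin{equation}\label{eq:smallmass}
\nu\big(B_{3R/4}(z)\setminus B_{T_0}(z)\big)\le2\eta .
\end{equation}
If $V_0\neq0$ we choose $\eta$ with $\lim\nu(B_1(0))>2\eta$, which forces $|z|\ge3R/4-1$.

\medskip\noindent{\bf Decay.} Let $\varrho(y)=\min\{|y|,|y-z|\}$. We claim that
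\begin{equation}\label{eq:decay}
v+\varrho|\nabla v|\le C\varrho^{2-n}\quad\text{on }B_{R/2}(z)\cap\{\varrho\ge1\}.
\end{equation}
This is clear where $\varrho\le2T_0+2$. Elsewhere let $s=\varrho(y)/4$. The ball $B_s(y)$ lies in the set in \eqref{eq:smallmass} and misses $B_1(0)$. So $v\le C$ on it, and its integral of $v^{(p-1)n/2}\le Cv^p$ is at most $C\eta$, with $C$ independent of $\eta$. For small $\eta$, Lemma \ref{l:reg} bounds $v(y)+s|\nabla v(y)|$ by a multiple of the mean of $v$ over $B_{s/4}(y)$. This mean is at most
$$
C\int(s+\hat d(y,\cdot))^{2-n}d\nu\le Cs^{2-n}\mathfrak m(R),
$$
which proves \eqref{eq:decay}. With $\psi(y)=\min\{|y|^{-a},|y|^{2-n}\}$ we deduce on $B_{R/2}(z)$
\begin{equation}\label{eq:maj}
\begin{aligned}
v^{2-j}|\nabla v|^j&\le C|y|^{-j}\psi^2+C(1+|y-z|)^{4-2n-j},\qquad j=0,1,2,\\
v^{p+1}&\le C|y|^{-2}\psi^2+C(1+|y-z|)^{2-2n}.
\end{aligned}
\end{equation}
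Since $n\ge5$, both $\psi^2$ and $\psi^2/|y|$ have integrable majorants independent of $k$. If $\xi\notin\cC$, the terms with $\psi$ can be omitted.

\medskip\noindent{\bf Boundary terms.} By \eqref{eq:decay}, the mass of $B_{R/2}(z)\setminus(B_T(z)\cup B_T(0))$ is $O(1/T)$. If $|z|\to\infty$, then either $V_0=0$ and $\nu(B_T(0))\to0$, or $B_T(0)$ misses $B_{R/2}(z)$ for large $k$. So in all cases
\begin{equation}\label{eq:tight}
\lim_{T\to\infty}\limsup_k\nu\big(B_{R/2}(z)\setminus B_T(z)\big)=0 .
\end{equation}
The functions
$$
b_k(y)=R^{n-2}\int_{M\setminus B_{R/2}(z)}\hat G(z+Ry,\cdot)\,d\nu
$$
are positive solutions on $B_{1/2}$ of linear equations converging to Laplace's equation. Moreover
$$
b_k(0)\simeq\mathfrak m(R)-\nu(B_{R/2}(z))=\mathfrak m(R)-1+o(1).
$$
Thus $b_k$ converges locally uniformly to a harmonic function $b\ge0$, and along a subsequence
\begin{equation}\label{eq:alt}
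b(0)>0\quad\text{or}\quad R^{2-n}=\mu^2 .
\end{equation}
By \eqref{eq:tight}, $R^{n-2}v(z+Ry)\to|y|^{2-n}+b(y)$ in $L^1_{loc}(B_{1/2})$. By \eqref{eq:decay} and elliptic estimates the convergence is in $C^1$ away from $0$ and from the limit of $-z/R$. Fix $r\in(0,\frac12)$ different from $\lim|z|/R$, and let $B=B_{rR}(z)$. Evaluating the boundary terms on the limit gives
\begin{equation}\label{eq:bdry}
\mathcal P=-R^{2-n}\Big(\frac{(n-2)^2}2\sigma b(0)+o(1)\Big),\qquad \int_{\partial B}T_{il}\mathbf n_i=O(R^{1-n}).
\end{equation}

\medskip\noindent{\bf Centring.} Put $D=1+|z|$ if $\xi\in\cC$ and $D=1/\mu$ otherwise. By \eqref{eq:maj} and the bounds on the coefficients, the last integral in \eqref{eq:dil} is $O(\mu^2D)$. Here we use $|y-z|\le|y|+|z|$ on the terms with $\psi$, and $|y|\le|y-z|+|z|$ on the others. The term with $\tau$ is non-negative. So \eqref{eq:alt} and \eqref{eq:bdry} give $R^{2-n}\le C\mu^2D$, and then \eqref{eq:trans} gives
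$$
\int_BY=O(R^{1-n})=o(\mu^2D).
$$
If $\xi\notin\cC$, dominated convergence yields $\mu^{-1}\int_BY\to\frac{(n-2)^2}2c_0\nabla\log\kappa(\xi)\ne0$, a contradiction. Hence $\xi\in\cC$, and
$$
\frac{|Y|}{\mu^2D}\le\frac{C\psi^2}{D|y|}+C(1+|y-z|)^{3-2n}.
$$
If $|z|\to\infty$, the integral of the first term tends to zero. So whether or not $z$ is bounded, we may pass to the limit in the variable $y-z$. By \eqref{eq:coef} and \eqref{eq:Z},
$$
0=\lim\frac1{\mu^2D}\int_BY=\frac{(n-2)^2}2c_0\,Q\lim\frac z{1+|z|}.
$$
As $Q$ is invertible, $z\to0$.

\medskip\noindent{\bf Balancing.} Now \eqref{eq:coef}, \eqref{eq:maj}, \eqref{eq:Z} and \eqref{eq:const} show that the last integral in \eqref{eq:dil} equals
$$
\mu^2\Big(\frac{(n-2)^2}2\int Q(y,y)U^{2^*}+o(1)\Big)=-\frac{(n-2)^3}4c_0(\beta(\xi)+o(1))\mu^2 .
$$
Also $R^{2-n}\simeq\mu^2$. Dividing \eqref{eq:dil} by $\frac{(n-2)^3}4c_0$, we obtain
$$
\tau E+\gamma R^{2-n}b(0)=(\beta(\xi)+o(1))\mu^2,\qquad E=\frac{1+o(1)}{c_0}\int_Bv^{p+1}.
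$$
The properties of $E$ follow from \eqref{eq:decay}. In particular $\beta(\xi)\ge0$, $\tau=O(\mu^2)$ and $\mu^\tau\to1$. Finally let $r_k=\mu R/4$. By \eqref{eq:tight} and $b_k(-z/R)\to b(0)$,
$$
(\kappa(\xi)\mu^2)^{\frac1{p-1}}\Omega_k(r_k)=\int_{M\setminus B_{R/4}(0)}\hat G(0,\cdot)\,d\nu=R^{2-n}(b(0)+o(1)),
$$
and \eqref{eq:bal} follows.
\end{proof}

If $f$ is $C^2$-close to $\kappa$, it has one critical point $\xi_f$ near each $\xi\in\cC$, and no others. Let $d_f$ be the distance to these points.

\begin{corollary}\label{c:univ}
There are a $C^2$-neighbourhood $\cN$ of $\kappa$ and $\tau_0,C>0$ such that every solution of \eqref{eq:E} with $f\in\cN$ and $0\le\tau\le\tau_0$ satisfies $u^{p-1}\le Cd_f^{-2}$.
\end{corollary}

\begin{proof}
Otherwise there are $f_k\to\kappa$ in $C^2$, $\tau_k\to0$ and solutions with $\max u_k^{p-1}d_k^2\to\infty$. Let $x_k$ maximize $\kappa u_k^{p-1}$ on the compact set $\{\kappa u_k^{p-1}d_k^2\ge1\}$, and call the maximum $\mu_k^{-2}$. Then $\mu_k\to0$ and (H1)--(H3) hold. By Proposition \ref{p:key} the coordinates of $x_k$ converge to some $y\ne0$ with $|y|^2U_{0,t}(y)^{\frac4{n-2}}\ge1$. But this quantity equals $t^2|y|^2/(t^2+|y|^2)^2\le\frac14$.
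\end{proof}

\section{Classification of blow-ups}\label{s:class}

Let $u$ be as in Corollary \ref{c:univ} and $\xi\in\cC$. Let $\bar u(r)$ be the mean of $u$ over the sphere of radius $r$ in normal coordinates at $\xi_f$, and set
$$
w(r)=(\kappa(\xi)r^2)^{\frac1{p-1}}\bar u(r),\qquad \theta=\frac{(n-2)^2}{2n}.
$$
Note that $\theta<\frac{n-2}2<p_*\theta$, so $p\theta-a\ge c>0$ for small $\tau$. By Corollary \ref{c:univ} and Lemma \ref{l:reg} we have $u\simeq\bar u$ and $r|\nabla u|+r^2|\nabla^2u|\le C\bar u$ on these spheres, and $w+r|w'|\le C$.

\begin{lemma}\label{l:scales}
After shrinking $\cN$ and $\tau_0$, there are $w_0,\rho,C>0$ such that on $(0,\rho]$ the following hold.
\begin{enumerate}[label=\rm(\roman*)]
\item Critical points of $w$ with $w\le w_0$ are non-degenerate minima. If $w\le w_0$ on $[r_1,r_2]$, then
\begin{equation}\label{eq:neck}
w(r)\le w(r_1)(r_1/r)^\theta+w(r_2)(r/r_2)^\theta\quad\text{on }[r_1,r_2].
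\end{equation}
\item All other critical points $r$ are non-degenerate maxima, with $w(r)\ge2w_0$ and $\tau\le Cr^2$.
\item If $w\ge w_0$ on $[r_1,r_2]$, then $r_2\le Cr_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\Delta_gu$ differs from the Euclidean Laplacian by $O(\bar u)$, in the variable $\log r$ we have
$$
\ddot w+(n-2-2a)\dot w=\big(a(n-2-a)+O(w^{p-1}+r^2)\big)w .
$$
For small $w_0,\rho,\tau_0$ the functions $r^{\pm\theta}$ are supersolutions of this linear equation where $w\le w_0$. This gives (i). We also take $3w_0<2^{\frac{2-n}2}$.

If (ii) or (iii) failed for all choices of $\cN,\tau_0,\rho,C$, we would have counterexamples with $f_k\to\kappa$ in $C^2$, $\tau_k\to0$ and radii tending to zero. Apply Proposition \ref{p:key} with $\mu_k=r$ or $\mu_k=r_2$. It gives $\tau_k=O(\mu_k^2)$ and $w_k(\mu_ks)\to(ts/(t^2+s^2))^{\frac{n-2}2}$ in $C^2_{loc}(0,\infty)$. This limit decays at both ends, and its only critical point is a non-degenerate maximum of height $2^{\frac{2-n}2}$. This is a contradiction.
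\end{proof}

We call the local maximum points $\mu_1>\dots>\mu_N$ of $w$ in $(0,\rho)$ the \emph{scales} of $u$ at $\xi$. Since $r|w'|\le C$, the lemma gives $\mu_j\le(1-c)\mu_{j-1}$. Each component of $\{w\ge w_0\}$ contains a scale or the point $\rho$, so
$$
w(r)\le Cr^\theta+C\sum_j\min\{r/\mu_j,\mu_j/r\}^\theta .
$$
We have $\int_{B_\rho}u^{p+1}\simeq\int_0^\rho w^{p+1}r^{n-3-2a}dr$, and $\mu_j^\tau\simeq1$ by (ii). Therefore
\begin{equation}\label{eq:energy}
cN\le\int_{B_\rho(\xi_f)}u^{p+1}\le C(N+1).
\end{equation}

Now let $f_k\to\kappa$ in $C^2$ and $\tau_k\to0$. By Corollary \ref{c:univ} we may assume that $u_k\to\omega$ in $C^2_{loc}(M\setminus\cC)$ and $u_k^p\to\omega^{p_*}$ in $L^1$. So $\omega$ satisfies Green's formula, and it is either zero or bounded below by a positive constant. By Proposition \ref{p:key}, radii tending to zero at which $w_k\ge c$ are comparable to scales, and at scales tending to zero the rescalings converge to $U$. Thus a scale tending to zero is not comparable to any other scale.

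Let $\xi$ be a blow-up point and rescale by $(\max_{B_\rho(\xi_k)}u_k)^{-1/a}$. The rescalings are bounded, and by Corollary \ref{c:univ} so are their maximum points. Hence they converge in $C^2_{loc}(\R^n)$ to a positive solution, which is centred by Proposition \ref{p:key}. It follows that the smallest scale $\underline\mu_k$ satisfies
\begin{equation}\label{eq:top}
\tau_k=O(\underline\mu_k^2),\qquad \underline\mu_k^2\,\kappa(\xi)\max_{B_\rho(\xi_k)}u_k^{\frac4{n-2}}\to1 ,
\end{equation}
and that $E_k\to1$ for this scale. For any other scale $\mu_k\to0$ we have $v_k\le C(|y|+\underline\mu_k/\mu_k)^{-a}$, whence $E_k\le C\mu_k/\underline\mu_k$ and $\tau_kE_k=o(\mu_k^2)$. So \eqref{eq:bal} always holds with $E_k=1$.

\begin{lemma}\label{l:bal}
Let $\mu_k\to0$ be scales at $\xi$. Let $s_k$ be the next larger scale, or $\rho$ if there is none.
\begin{enumerate}[label=\rm(\alph*)]
\item If $s_k\to0$, then $\tau_k+\gamma(\mu_k/s_k)^{\frac{n-2}2}=(\beta(\xi)+o(1))\mu_k^2$. In particular $n\ge7$.
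\item If $\liminf s_k>0$, then $\omega$ extends continuously to $\xi$ and
$$
\tau_k+\gamma\big(\kappa(\xi)\mu_k^2\big)^{\frac{n-2}4}(\omega(\xi)+o(1))=(\beta(\xi)+o(1))\mu_k^2 .
$$
\end{enumerate}
\end{lemma}

\begin{proof}
By Proposition \ref{p:key}, $w(r)\le C(\mu/r)^{n-2-a}$ on $[\mu,r_k]$. Hence $w(r_k)\to0$, $r_k/s\to0$ and $r_k^{-a}w(r_k)\le C\mu^{2-a}$. There is a fixed $\delta>0$ with $w\le w_0$ on $[r_k,\delta s]$ for large $k$, since otherwise there would be a scale between $\mu$ and $s$. For fixed $\eta\le\delta$, estimate \eqref{eq:neck} gives
\begin{equation}\label{eq:Omega}
0\le\Omega_k(r_k)-\Omega_k(\eta s)\le C\int_{r_k}^{\eta s}r^{-a-1}w^p\,dr\le o(\mu^{2-a})+Cw(\delta s)^ps^{-a}\eta^{p\theta-a}.
\end{equation}
The first error term contributes $o(\mu^2)$ to \eqref{eq:bal}.

In case (a) the rescalings at $s$ converge to $U$, and $\Omega_k(Ts)\le C(Ts)^{-a}$ by Corollary \ref{c:univ}. So
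$$
(\kappa(\xi)s^2)^{\frac{n-2}4}\Omega_k(\eta s)\to\frac n\sigma\int_{|y|>\eta}|y|^{2-n}U^{p_*},
$$
which tends to $U(0)=1$ as $\eta\to0$. This proves the formula. It implies $\mu^{n-6}\le Cs^{n-2}\to0$, so $n\ge7$.

In case (b), \eqref{eq:neck} gives in the limit $\omega^{p_*}\le Cd(\xi,\cdot)^{c-2}$ near $\xi$. By Green's formula $\omega$ is continuous at $\xi$, and $\lim_{\eta\to0}\lim_k\Omega_k(\eta s)=\omega(\xi)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:class}]
Corollary \ref{c:univ}, Proposition \ref{p:key} and \eqref{eq:nd} give $S\subset\cC_-$. By \eqref{eq:top} we have $(\max u_k)^{\tau_k}\to1$, and the pointwise bound follows. Fix $\xi\in S$.

Suppose that $\omega$ is unbounded near $\xi$. Then case (b) never occurs, along any subsequence. Since the smallest scale tends to zero, induction shows that for each $j$ the scale $\mu_{j,k}$ exists for large $k$ and stays away from zero. So $N_k\to\infty$, and by a diagonal argument each $\mu_{j,k}$ converges. As $\mu_{j,k}\le C(1-c)^j$, case (a) gives $n\ge7$ and \eqref{eq:tower}. The limiting scales provide infinitely many disjoint annuli on which $\int\omega^{2^*}\ge c$. The other assertions of (T) were noted before Lemma \ref{l:bal}.

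Suppose that $\omega$ is bounded near $\xi$. For small $\rho'$ all scales below $\rho'$ tend to zero, and (b) applies to the largest of them, $\mu_k$. If there were two such scales, then (a) would give $n\ge7$, and (b) would give $\tau_k/\mu_k^2\to\beta(\xi)>0$. But $\tau_k=O(\underline\mu_k^2)=o(\mu_k^2)$. So there is only one. By \eqref{eq:neck},
$$
\lim_{T\to\infty}\limsup_k\int_{B_{1/T}(\xi_k)\setminus B_{T\mu_k}(\xi_k)}u_k^{2^*}=0 .
$$
Hence $u_k-\omega-\varphi_{\xi_k,\mu_k}\to0$ near $\xi$ in $L^{2^*}$, and by the equation also in $W^{1,2}$. For $n\ge6$ the rate in (S) follows from (b), because $\gamma\kappa=K/4$ if $n=6$.

Finally let $n=5$. All points of $S$ carry a single bubble, and (b) forces $\omega(\xi)=0$. So $\omega\equiv0$ and $\ell_k:=\int u_k^p\to0$. Let $\bar\mu_k$ be the largest of the scales at the points of $S$. By Green's formula and the Harnack inequality, $u_k\le C\ell_k$ on compact subsets of $M\setminus S$. Near $S$ we integrate the bound of Proposition \ref{p:key} on $B_{r_k}$, and \eqref{eq:neck} on $[r_k,\delta s]$. This gives $\ell_k\le C\bar\mu_k^{3/2}+C\ell_k^p$, so $\ell_k\le C\bar\mu_k^{3/2}$. By \eqref{eq:Omega} with $\eta=\delta$, formula \eqref{eq:bal} becomes
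$$
\tau_k=(\beta(\xi)+o(1))\mu_k^2+O\big(\mu_k^{3/2}\bar\mu_k^{3/2}\big).
$$
At the point with scale $\bar\mu_k$ this gives $\tau_k\simeq\bar\mu_k^2$. By \eqref{eq:top} all scales are then comparable, and $\tau_k/\mu_k^2\to\beta(\xi)$ at every $\xi\in S$.
\end{proof}

\section{Existence, uniqueness and the second variation}\label{s:ex}

We prove Theorem \ref{t:ex}. We work with \eqref{eq:E} for $f=\kappa\phi^{-\tau}$, and divide $I=I_\tau$ and $\|\cdot\|^2$ by $c_n$. The parameter $\zeta=(z_\xi,t_\xi)_{\xi\in S}$ varies in a small closed ball $\mathcal B$ centred at $\zeta_*=(0,\beta_\omega(\xi)^{-1/2})_{\xi\in S}$. With a fixed cut-off $\chi$ equal to one near the origin, set
$$
W=\omega+\sum_{\xi\in S}\Phi_\xi,\qquad
\Phi_\xi(\exp_\xi\sqrt\tau y)=\chi(\sqrt\tau y)\,\lambda_\xi^{-1}U_{z_\xi,t_\xi}(y),\qquad
\lambda_\xi=(\kappa(\xi)\tau)^{\frac1{p-1}} .
$$
The $\Phi_\xi$ have disjoint supports. We write $W_l,W_{lm}$ for derivatives in $\zeta$. They are bounded in norm, and pointwise by $C\sum\Phi_\xi$. The Gram matrix of the $W_l$ is uniformly positive definite.

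\begin{lemma}\label{l:exp}
Uniformly on $\mathcal B$ we have $\|\partial_\zeta^\alpha(I'(W))\|=O(\tau^{3/4})$ for $|\alpha|\le2$, and $\partial_\zeta^\alpha(I(W))=\tau(\partial^\alpha_\zeta\Psi+o(1))$ for $|\alpha|=1,2$, where
$$
\Psi(\zeta)=\frac{(n-2)^3}4c_0\sum_{\xi\in S}\kappa(\xi)^{\frac{2-n}2}\Big(-\log t_\xi+\frac{\beta_\omega(\xi)}2t_\xi^2-\frac{Q_\xi(z_\xi,z_\xi)}{n-2}\Big).
$$
\end{lemma}

\begin{proof}
The error $PW-n(n-2)fW^p$ is the sum of $P\omega-n(n-2)f\omega^p=O(\tau)$, which does not depend on $\zeta$, and of the terms
$$
\mathcal R_\xi=P\Phi_\xi-n(n-2)f\Phi_\xi^p-n(n-2)fJ(\Phi_\xi),\qquad J(s)=(\omega+s)^p-\omega^p-s^p .
$$
Either $\omega=0$ or $p\le2$, so $|J|+s|J'|+s^2|J''|\le Cs$ for $s>0$. Write $V=U_{z_\xi,t_\xi}$. In the variable $y$ we have $f/\kappa(\xi)=1+O(\tau|y|^2)$, $g^{ij}=\delta^{ij}+O(\tau|y|^2)$ and $|V^p-V^{p_*}|\le C\tau V$. Hence
\begin{equation}\label{eq:err}
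|\lambda_\xi\partial_\zeta^\alpha\mathcal R_\xi|\le CU(y),\qquad|\alpha|\le2,
\end{equation}
also in the region of the cut-off. Thus $|\partial_\zeta^\alpha\mathcal R_\xi|\le C\tau^{3/4}d(\xi,\cdot)^{-\frac{n+1}2}$. The last factor lies in $L^{\frac{2n}{n+2}}$, which proves the first claim.

For fixed $y$, and with its derivatives in $\zeta$, the function $\lambda_\xi\mathcal R_\xi$ converges to
$$
-\partial_i(Z^{ij}\partial_jV)-n(n-2)V^{p_*}\big(\tfrac12Q(y,y)-\log V\big)-48\,\delta_{n,6}\,\kappa(\xi)\omega(\xi)V .
$$
This is the first variation of
$$
\mathcal F_\xi(V)=\int\Big[\frac12Z^{ij}\partial_iV\partial_jV-\frac{(n-2)^2}2V^{2^*}\Big(\frac12Q(y,y)-\log V+\frac1{2^*}\Big)-24\,\delta_{n,6}\,\kappa(\xi)\omega(\xi)V^2\Big].
$$
We have $U^2\in L^1$ and $\lambda_\xi^{-2}\tau^{n/2}=(1+o(1))\kappa(\xi)^{\frac{2-n}2}\tau$. By \eqref{eq:err} and dominated convergence, the first and second derivatives of $I(W)/\tau$ converge to those of $\sum\kappa(\xi)^{\frac{2-n}2}\mathcal F_\xi(U_{z_\xi,t_\xi})$. By \eqref{eq:Z} and \eqref{eq:const} this sum is $\Psi$ up to an additive constant.
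\end{proof}

Let $\mathcal H_\zeta$ be the orthogonal complement of the $W_l$, and $\Pi$ the projection onto it.

\begin{lemma}\label{l:inv}
The form $I''(W)$ is uniformly non-degenerate on $\mathcal H_\zeta$, with index $\ind(\omega)+|S|$.
\end{lemma}

\begin{proof}
We have $W^{p-1}-\omega^{p_*-1}-\sum\Phi_\xi^{p-1}\to0$ in $L^{n/2}$. So in operator norm $I''(W)=\mathrm{Id}-\mathcal T_\omega-\sum\mathcal T_\xi+o(1)$, where the compact operators $\mathcal T$ represent the corresponding potentials. By assumption $1$ is not an eigenvalue of $\mathcal T_\omega$, and exactly $\ind(\omega)$ eigenvalues exceed $1$.

The model for $\mathcal T_\xi$ is the compact operator on $D^{1,2}(\R^n)$ with potential $n(n+2)U_{z,t}^{p_*-1}$. It has the simple eigenvalue $p_*$, the eigenvalue $1$ with eigenspace spanned by $\partial_zU_{z,t},\partial_tU_{z,t}$, and otherwise only eigenvalues below $1$, see \cite{BE}. Up to an arbitrarily small error in norm, $\mathcal T_\xi$ is a finite spectral truncation of this model, with the eigenfunctions cut off and rescaled. One sees this by testing on bounded sequences and taking weak limits after rescaling. The rescaled eigenfunctions tend weakly to zero and concentrate at $\xi$. So they are asymptotically orthogonal to those for other points of $S$ and to the eigenfunctions of $\mathcal T_\omega$. The spectra therefore add up in the limit, and passing to $\mathcal H_\zeta$ removes exactly the eigenvalue $1$.
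\end{proof}

\begin{proof}[Proof of Theorem \ref{t:ex}]
The map $I''$ is uniformly continuous on bounded sets, uniformly in $\tau$. By the two lemmas and the contraction principle, $\Pi I'(W+v)=0$ has a unique solution $v=v(\zeta)$ in a ball of fixed small radius in $\mathcal H_\zeta$. It is of class $C^1$ in $\zeta$, and $\|v\|=O(\tau^{3/4})$. The function $u=W+v$ solves \eqref{eq:E} exactly when all $\Xi_l(\zeta):=I'(u)W_l$ vanish, and it is then positive by the maximum principle.

To control the effect of $v$, we differentiate in $\zeta$ with $v$ held fixed. Since $|W_l|+|W_{lm}|\le CW$, Taylor's formula gives for $|\alpha|=1,2$
$$
\partial_\zeta^\alpha\big(I(W+v)-I(W)\big)=\partial_\zeta^\alpha(I'(W))v+O\Big(\int W^{p-1}v^2+|v|^{p+1}\Big)=O(\tau^{3/2}).
$$
Hence $\Xi=\tau(\nabla\Psi+o(1))$. At a zero of $\Xi$ the term $I'(u)W_{lm}$ vanishes, and so
\begin{equation}\label{eq:hess}
I''(u)[W_l,W_m]=\tau(\partial_{lm}\Psi+o(1)),\qquad\|I''(u)W_l\|=O(\tau^{3/4}).
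\end{equation}
The second estimate follows from Lemma \ref{l:exp} and $|u_+^{p-1}-W^{p-1}|W\le C(W^{p-1}|v|+|v|^p)$.

Differentiating $\Pi I'(u)=0$ and $\langle v,W_l\rangle=0$ at a zero of $\Xi$, we get $\|\partial_\zeta v\|=O(\tau^{3/4})$. Thus $D\Xi=\tau(\nabla^2\Psi+o(1))$ there. The only critical point of $\Psi$ is $\zeta_*$, and it is non-degenerate of index $\sum(n-m(K,\xi))$. So $\Xi$ has degree $\pm1$ on $\mathcal B$, all its zeros tend to $\zeta_*$, and their Jacobians have the same non-zero sign. There is therefore exactly one zero, which defines $u_{\tau,\omega,S}$. By \eqref{eq:hess}, the Schur complement of $I''(u)|_{\mathcal H_\zeta}$ in $I''(u)$ is $\tau(\nabla^2\Psi(\zeta_*)+o(1))$. With Lemma \ref{l:inv} this gives non-degeneracy and the index. Since $\|u_{\tau,\omega,S}-W_{\zeta_*}\|\to0$, Theorem \ref{t:class} shows that the limit is $\omega$ and the blow-up set is $S$.

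Conversely, let $u_k$ have this limit and blow-up set. By Theorem \ref{t:class}, $\tau_k>0$ for large $k$ and $\|u_k-W_{\zeta_*}\|\to0$. A minimizer $\zeta_k\in\mathcal B$ of $\|u_k-W_\zeta\|$ tends to $\zeta_*$. So $u_k-W_{\zeta_k}$ is a small element of $\mathcal H_{\zeta_k}$. It must equal $v(\zeta_k)$, and $\Xi(\zeta_k)=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:main}]
It suffices to argue along subsequences. Parts (i)--(iii) follow from Theorems \ref{t:class} and \ref{t:ex}. For the compactness in (ii), note also that $\max u\ge c$ by Green's formula. In case (T), formula \eqref{eq:tower} gives $\mu_{j,k}\le\mu_{j-1,k}^{(n-3)/(n-6)}$ for large $j,k$. Since $\tau_k\le C\mu_{N_k,k}^2$, we get $N_k\le C\log\log(1/\tau_k)$. Now (iv) follows from \eqref{eq:energy}.
\end{proof}

\section{Existence of infinite towers}\label{s:tower}

We prove Theorem \ref{t:tower}. We choose $K$ with a saddle point at which $\Delta K<0$, while $\Delta K>0$ on a long surrounding annulus. No bubble can have its scale in this annulus, so the number of bubbles inside it is stable.

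\medskip\noindent{\bf The curvatures.} Let $\mathcal G$ be as in Lemma \ref{l:dense}. Any non-empty $C^0$-open subset of $\mathcal G$ contains a smooth Morse function $K_0$ whose Laplacian vanishes at exactly one critical point $\xi$. Indeed, near $\xi$ we may take a constant plus a non-degenerate traceless quadratic form. Let $g,\phi,\cN,\tau_0,w_0,\rho$ be associated with $K_0$ as in Corollary \ref{c:univ} and Lemma \ref{l:scales}, which do not require \eqref{eq:nd}. In normal coordinates at $\xi$ let $q(y)=\chi(y)|y|^2$, with a cut-off $\chi$ of small support, and set
$$
K_+=K_0+\varepsilon q,\qquad K^k=K_+-2\varepsilon k^{-2}q(k\,\cdot),\qquad \cO_k=\{K:\|K-K^k\|_{C^2}<1/k\}.
$$
Fix $\varepsilon>0$ small. Then $K_+$ and $K^k$ have the same critical points as $K_0$, and $\Delta K_+(\xi)=2n\varepsilon=-\Delta K^k(\xi)$. Moreover $K_+\in\mathcal G$ has a non-degenerate solution $\omega$. For large $k$, each $K\in\cO_k$ is Morse, satisfies \eqref{eq:nd}, and has negative Laplacian at its critical point $\xi_K$ near $\xi$. It suffices to prove the theorem for all $K\in\cO_k$, with $k$ large.

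Call $u$ a \emph{$k$-solution} if it solves \eqref{eq:sub} with $K\in\cO_k$ and $0\le\tau\le1/k$. For large $k$ the corresponding $f$ lies in $\cN$. The function $w$ and the scales below are those of $u/\phi$ at $\xi$.

\medskip\noindent{\bf A gap between scales.} There are $T>0$ and $\rho_1\in(0,\rho)$ such that all $k$-solutions with $k$ large satisfy
\begin{equation}\label{eq:gap}
w<w_0\quad\text{on }[T/k,\rho_1].
\end{equation}
Otherwise $w_k(\mu_k)\ge w_0$ along a sequence with $\mu_k\to0$ and $k\mu_k\to\infty$. Then (H1)--(H3) hold with $K_+$ as the limiting curvature. Proposition \ref{p:key} gives $\Delta K_+(\xi)\le0$, a contradiction.

Put $\|u\|_*=\|u\|_{L^1(M)}+\sup_{M\setminus B_{\rho_1}(\xi)}|u|$, and consider $k$-solutions $u_k$ with $\|u_k-\omega\|_*\le\delta\le1$ and $k\to\infty$. By \eqref{eq:gap} and \eqref{eq:neck}, any limit $u_\infty$ satisfies $u_\infty^{p_*}\le Cd(\xi,\cdot)^{c-2}$. By Green's formula it is a solution of \eqref{eq:crit} for $K_+$, bounded by a constant independent of $\delta$ and of the sequence. Non-negative solutions with this bound form a compact set, in which $\omega$ is isolated. So we can fix $\delta<\|\omega\|_*$ such that necessarily $u_\infty=\omega$, and then $\|u_k-\omega\|_*\to0$.

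The same use of Green's formula, with Lemma \ref{l:scales}, gives the following bound:
\begin{equation}\label{eq:bounded}
\text{if $\|u-\omega\|_*\le\delta$ and $u$ has no scale below $r>0$, then $\max u\le C(r)$.}
\end{equation}
In particular, if the $u_k$ above have no scale below $\rho_1$, they converge to $\omega$ uniformly.

Let $\Sigma_N(K,\tau)$ be the set of solutions with $\|u-\omega\|_*\le\delta$ and exactly $N$ scales below $\rho_1$. We fix $k$ so large that the following hold for $(K,\tau)\in\cO_k\times[0,1/k]$.
\begin{enumerate}[label=(\Alph*)]
\item All elements of $\Sigma_N(K,\tau)$ satisfy $\|u-\omega\|_*\le\delta/2$.
\item $\Sigma_0(K,\tau)$ consists of one non-degenerate solution, by the implicit function theorem.
\item $\Sigma_N(K,1/k)=\emptyset$ for $N\ge1$. Indeed, a scale below $\rho_1$ forces $\tau\le CT^2/k^2$, by \eqref{eq:gap} and Lemma \ref{l:scales}.
\end{enumerate}
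All critical points of $w$ are non-degenerate, and $\rho_1$ is never a scale. So the number of scales below $\rho_1$ is locally constant. With (A), this shows that the triples $(K,\tau,u)$ with $u\in\Sigma_N(K,\tau)$ form an open and closed subset of the set of all solutions in $\cO_k\times[0,1/k]\times C^0(M)$. By \eqref{eq:energy}, $\|u\|^2\simeq N+1$ on this subset.

\begin{lemma}\label{l:cpt}
Let $u_m\in\Sigma_N(K_m,\tau_m)$ with $N\ge1$ and $(K_m,\tau_m)\to(K,\tau)$ in $\cO_k\times[0,1/k]$. Along a subsequence, either $u_m$ converges to an element of $\Sigma_N(K,\tau)$, or $\tau=0$ and $u_m$ blows up only at $\xi_K$, with limit $\omega'\in\Sigma_{N-1}(K,0)$ and
\begin{equation}\label{eq:Theta}
\Theta(\tau_m,u_m):=\kappa(\xi_K)\tau_m\max u_m^{\frac4{n-2}}\to\beta(\xi_K)>0 .
\end{equation}
\end{lemma}

\begin{proof}
If $\tau>0$, the scales are bounded below by Lemma \ref{l:scales}, and \eqref{eq:bounded} gives compactness. Suppose that $\tau=0$ and that $u_m$ blows up. The energy is bounded, so by Theorem \ref{t:class} and Remark \ref{r:intro}(iii) there is a single bubble, at $\xi_K$, of some width $\mu_m$. Then \eqref{eq:Theta} follows from \eqref{eq:top}.

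It remains to count scales. Those that stay away from zero correspond bijectively to the scales of $\omega'$, by non-degeneracy. Around any scale an annulus carries a fixed amount of $\int u_m^{2^*}$, so the scales tending to zero are comparable to $\mu_m$. The centre $\xi_{f_m}$ used for $w$ is within $O(\tau_m)=o(\mu_m)$ of the centre of the bubble. By $C^2_{loc}$-convergence of the rescalings there is exactly one such scale.
\end{proof}

\noindent{\bf Counting.} Consider the Leray--Schauder degree, modulo two, of $u\mapsto u-L_{g_0}^{-1}(Ku_+^p)$ on $C^0(M)$. It is defined for each compact and relatively open set of zeros, and it is constant along compact and relatively open families over a segment of parameters. By Lemma \ref{l:cpt}, $\Sigma_N(K,0)$ has a degree $D_N$, which does not depend on $K\in\cO_k$. By (B), $D_0=1$. By the lemma and (C), $\Sigma_N(K,\tau)$ has degree zero whenever $N\ge1$ and $\tau>0$.

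The derivative of $(K,u)\mapsto L_{g_0}u-Ku^{p_*}$, from $C^2\times W^{2,2n}$ to $L^{2n}$, is onto at each positive solution. Indeed its $u$-part is Fredholm of index zero and its $K$-part has dense range. By the Sard--Smale theorem \cite{Sm}, there is $K\in\cO_k$ for which all solutions of \eqref{eq:crit} are non-degenerate. For this $K$ the sets $\Sigma_N(K,0)$ are finite. Let $N\ge1$. By Lemma \ref{l:cpt} and Theorem \ref{t:ex}, for small $\tau>0$ every element of $\Sigma_N(K,\tau)$ is
\begin{itemize}
\item either the continuation of an element of $\Sigma_N(K,0)$,
\item or one of the solutions $u_{\tau,\omega',\{\xi_K\}}$ with $\omega'\in\Sigma_{N-1}(K,0)$.
\end{itemize}
Conversely all of these lie in $\Sigma_N(K,\tau)$, by openness and by the count in the proof of the lemma. They are distinct and non-degenerate. Hence $D_N+D_{N-1}=0$ modulo two, and $D_N=1$ for all $N$. So $\Sigma_N(K,0)\neq\emptyset$ for \emph{every} $K\in\cO_k$, which proves (i).

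For (ii) fix $K\in\cO_k$ and $N\ge1$. By Lemma \ref{l:cpt} the set of pairs $(\tau,u)$ with $u\in\Sigma_N(K,\tau)$ and $\Theta\le\beta(\xi_K)/2$ is compact. Its slice at $\tau=0$ has odd degree, and its slice at $\tau=1/k$ is empty. So it is not relatively open, and it contains a pair $(\tau_N,u_N)$ with $\Theta=\beta(\xi_K)/2$. Then $\tau_N>0$, and $\tau_N\to0$ by Lemma \ref{l:scales}. The energy of $u_N$ diverges, so a subsequence forms a tower at $\xi_K$. By \eqref{eq:top}, its smallest scale satisfies $\tau_N/\underline\mu^2\to\beta(\xi_K)/2$. Thus \eqref{eq:tower} gives $\mu_j^{n-6}\ge c\mu_{j-1}^{n-2}$ for all large $j$, including the last one. Each fixed scale stays away from zero, so the number of scales is at least $c\log\log(1/\tau_N)$. Now \eqref{eq:energy} completes the proof. \qed

\section{Appendix: a density lemma and list of constants}

The second step of the following proof is a version of the perturbation theorem of Kazdan and Warner \cite{KW2}.

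\begin{lemma}\label{l:dense}
Let $\mathcal G$ be the set of positive $K\in C^0(M)$ for which \eqref{eq:crit} has a non-degenerate solution in $W^{2,2n}$. Then $\mathcal G$ is open and dense among positive continuous functions.
\end{lemma}

\begin{proof}
Openness, and the continuous dependence of the solution on $K$, follow from the implicit function theorem. For density we take $g=g_0$ in \eqref{eq:E}. Given $K$, fix $x_0$ and let $\varphi$ be $\varphi_{x_0,\mu}$ with the distance replaced by $((n-2)\sigma G(x_0,\cdot))^{\frac1{2-n}}$. Let $u$ solve $Pu=n(n-2)\kappa\varphi^{p_*}$. We claim that $u/\varphi\to1$ uniformly as $\mu\to0$. At points with $d=d(x,x_0)=O(\mu)$ this is Green's formula for $U$. If $d/\mu\to\infty$, the ball $B_{\sqrt{\mu d}}(x_0)$ contributes $(1+o(1))\varphi(x)$ to Green's formula for $u(x)$, and its complement contributes $O(\mu/d)\varphi(x)$. Thus $L_{g_0}u/u^{p_*}=K(\varphi/u)^{p_*}$ is uniformly close to $K$. By smoothing the right-hand side we may take $u$ smooth.

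Let $V=L_{g_0}u/u>0$. The problem $L_{g_0}\psi=\Lambda V\psi$ has first eigenvalue $1$, with eigenfunction $\psi_0$ proportional to $u$. The solution $u$ is degenerate exactly when $p_*$ is an eigenvalue. In that case let $\psi_1,\dots,\psi_l$ span the eigenspace, with $\psi_0,\dots,\psi_l$ orthonormal in $L^2(V)$. There is a point with $\sum_{i\ge1}\psi_i^2\ne\psi_0^2$. Otherwise integration gives $l=1$, and $\psi_1$ has no zero, against orthogonality. For a bump function $\chi$ at this point, the matrix $\int\chi(\psi_i\psi_j-\delta_{ij}\psi_0^2)$, $1\le i,j\le l$, has non-zero eigenvalues $e_i$. Replace $V$ by $V+t\chi$. The ratios of the eigenvalues near $p_*$ to the first one become $p_*(1-te_i+o(t))$, which differ from $p_*$ for small $t\neq0$. The new first eigenfunction $u_t$, normalized to be close to $u$, is then a non-degenerate solution for the nearby curvature $L_{g_0}u_t/u_t^{p_*}$.
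\end{proof}

The constants used above are Beta integrals or follow by scaling:
\begin{equation}\label{eq:const}
\begin{gathered}
\int U^{p_*}=\frac\sigma n,\qquad c_0=\frac{\sigma\,\Gamma(n/2)^2}{2\,\Gamma(n)},\qquad \gamma=\frac{2\sigma}{(n-2)c_0},\\
\int Q(y,y)U_{z,t}^{2^*}=c_0\Big(Q(z,z)+\frac{t^2\operatorname{tr}Q}{n-2}\Big),\qquad
\int U_{z,t}^{2^*}\log U_{z,t}=\mathrm{const}-\frac{n-2}2c_0\log t .
\end{gathered}
\end{equation}
For $n=6$ we have $c_0=\sigma/60$, $\gamma=30$, $\kappa=K/120$ and $\int U_{z,t}^2=\sigma t^2/6$.

\end{document}
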